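\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{ques}{Question}
\newtheorem*{bc}{Theorem (Bergeron--Clozel)}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\W}{\mathbb W}
\newcommand{\EE}{\mathbb E}

\title{Gap Rigidity on Congruence Quotients\\ of the Complex Unit Ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $X=\Gamma\backslash B^n$ be a quotient of the complex unit ball by a torsion-free discrete group of automorphisms. We want to recognize its totally geodesic subvarieties by an inequality rather than by an equation. Following Eyssidieux--Mok \cite{EM1,EM2}, a compact complex submanifold $S\subset X$ is called $\epsilon$-geodesic if its second fundamental form $\sigma$ satisfies $\sup|\sigma|\le\epsilon$. Gap rigidity holds for $(B^n,B^k)$ if, for some $\epsilon>0$ independent of $\Gamma$, all $\epsilon$-geodesic submanifolds of dimension $k$ are totally geodesic. For domains of higher rank, \cite{EM2} gives a criterion for gap rigidity in terms of tangent planes. On the ball all tangent $k$-planes are equivalent and the criterion says nothing. Whether gap rigidity holds for $(B^n,B^k)$ is Question~1 of \cite{EM2}.

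Cao--Mok \cite{CM} proved that $S$ is totally geodesic if $2k>n$ and $S$ is itself a ball quotient. For $k=1$ gap rigidity fails: Bronstein \cite{Br} constructed non-geodesic holomorphic curves with arbitrarily small second fundamental form in quotients of $B^2$ of infinite volume. For $k\ge2$, with no hypothesis on the uniformization of $S$, we know of no earlier result. On the numerical side, total geodesy is the equality case of the relative proportionality inequality (Hirzebruch--H\"ofer \cite{BHH}, see also \cite{MVZ}). By Koziarz--Maubon \cite{KM}, and M\"oller--Toledo \cite{MT} for surfaces, a fixed compact $X$ carries only finitely many exceptional totally geodesic divisors. Hwang--To \cite{HT} bound the volume of any subvariety from below in terms of the injectivity radius. These results do not separate the geodesic subvarieties from the others by a uniform gap.

We prove such gaps on compact Shimura varieties of ball type. In the first section we answer the question of Eyssidieux--Mok affirmatively for all compact congruence quotients when $k>2n/3$. In the second we treat hypersurfaces in dimension $n\ge4$, with arbitrary singularities, and replace the pointwise hypothesis by numerical ones. An irreducible hypersurface is totally geodesic if it is close to equality in the proportionality inequality. It is also totally geodesic as soon as its volume is less than a fixed fraction of the volume of $X$. The last statement is false for non-congruence lattices. All constants depend only on $n$.

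The idea is as follows. The projector on the normal space of an almost geodesic $S$ is an almost flat section of a local system on $X$. Multiplied by the current $[S]$, it gives an almost closed form on $X$. The automorphic spectral gap corrects this to a closed form, and Hodge theory on $S$ forbids such a form unless $S$ is totally geodesic. The use of a spectral gap to correct forms dual to geodesic cycles comes from Bergeron--Clozel \cite{BC1}. Our only arithmetic input is their description of the automorphic spectrum \cite{BC2}, which rests on the endoscopic classification of Arthur and C.~P.~Mok.

\section{Gap rigidity in the complex topology}

\subsection{Statement of main result}

Put $B=B^n$ and $G=PU(n,1)$. By a \emph{congruence quotient} we mean a compact manifold $X=\Gamma\backslash B$, where $\Gamma\subset G$ is torsion-free and is the image of a congruence subgroup of a unitary group over a totally real field. This group is $U(n,1)$ at one real place and compact at the others.

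\begin{theo}\label{t1}
Let $2n/3<k<n$. There is $\epsilon=\epsilon(n)>0$ such that, in every congruence quotient of $B^n$, every $\epsilon$-geodesic compact complex submanifold of dimension $k$ is totally geodesic.
\end{theo}

Throughout, $c=n-k\ge1$ and $n>3c$. Constants $C$ depend only on $n$ and on their subscripts. Balls and kernels are always taken in $B$, so the injectivity radius of $X$ plays no role.

\subsection{Basic facts and notations}

\subsubsection{Planes and the adjoint local system}

Points of $B$ are negative lines in $V=\mathbb C^{n,1}$, represented by vectors with $\langle x,x\rangle=-1$. We normalize the K\"ahler form $\omega$ by $\cosh d(x,y)=|\langle x,y\rangle|$, fix an origin $o$, and write $B_r=B(o,r)$. The tautological line bundle $L$ satisfies $c_1(L)=\omega/\pi$ and $TB\otimes L=V/L$. Numerically $K_X=(n+1)L$.

A \emph{plane} is a totally geodesic $Z\cong B^k$. It corresponds to a subspace $V_Z\subset V$, and $\sinh d(x,Z)$ is the length of the projection of $x$ on $V_Z^\perp$. Its normal bundle $V_Z^\perp\otimes L^{-1}$ has Euler form $(-\omega/\pi)^c$. A $k$-dimensional subvariety $S\subset X$ is called totally geodesic if its full preimage $\tilde S\subset B$ is a union of planes.

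Let $\W$ be the local system of traceless self-adjoint endomorphisms of $V$. It is a real polarized variation of Hodge structure of types $(-1,1),(0,0),(1,-1)$, and we give it the Hodge metric. Let $\Pi_Z\in\W$ be the traceless part of the orthogonal projector on $V_Z^\perp$. At a smooth point $y\in\tilde S$, let $Z_y$ be the plane tangent to $\tilde S$ and put $\Pi(y)=\Pi_{Z_y}$.

\subsubsection{The automorphic spectrum}

Let $I(\tau,s)$ be the principal series of $G$ attached to a highest weight $\tau=(\tau_1,\dots,\tau_{n-1})$ of $U(n-1)$ and to $s\in\mathbb C$. It is unitary for imaginary $s$, and its infinitesimal character has coordinates
\[
\tau_i+\tfrac n2-i\quad(1\le i\le n-1),\qquad \tfrac12\big(\pm s-\textstyle\sum\tau_i\big).
\]
Put $\theta=1-2/((n+1)^2+1)$. We shall use only that $0<\theta<1$.

\begin{bc}
Let $X=\Gamma\backslash B$ be a congruence quotient.
\begin{itemize}
\item[\rm(a)] Every eigenvalue of the Laplacian $\Delta$ on functions is of the form $n^2-s^2$, with $s\in n+2\mathbb Z$ or $|\operatorname{Re}s|\le\theta$.
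\item[\rm(b)] If a subquotient of $I(\tau,s)$ with $s\in\mathbb R\setminus\mathbb Z$ occurs in $L^2(\Gamma\backslash G)$, then $|s|\le\theta$.
\end{itemize}
\end{bc}

Part (a) is \cite[Th\'eor\`eme 2.1]{BC2}, and (b) is contained in its proof. Indeed, by Lemme~2.3 there, the infinitesimal character comes from an Arthur parameter. In case (b) exactly two coordinates lie outside $\frac12\mathbb Z$, and their difference is not an integer. They therefore come from two characters $z^p\bar z^q$ and $z^{-q}\bar z^{-p}$ with trivial $SL_2$-factor, and $|s|=|p+q|\le\theta$ by \cite[(2.4)]{BC2}.

\subsubsection{Limits of subvarieties}

We take limits at a random base point, in the manner of Benjamini--Schramm \cite{BS}. Since local volumes need not be bounded, we use a weight.

Let $S\subset X$ be a $k$-dimensional subvariety of a compact quotient, with volume measure $\mu$ on $\tilde S$. Through $y\mapsto(y,Z_y)$ we also regard $\mu$ as a measure on the space $\mathcal F$ of pairs $(y,Z)$ with $y\in Z$. Each plane $Z$ has likewise a measure $\mu_Z$. Put
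\[
M(x)=\int\cosh^{-4n}d(x,y)\,d\mu(y),\qquad I=\int_XM^3 .
\]
Then $|\nabla\log M|\le4n$ and $\mu(B(x,r))\le C_rM(x)$. As $\cosh^{-4n}d(o,\cdot)$ is integrable on $B$, Fubini's theorem and Young's inequality give
\begin{equation}\label{e1}
C^{-1}\int_SM^2\,d\mu\ \le\ I\ \le\ C\int_X\mu(B(x,1))^3\,dx .
\end{equation}
Give $\Gamma\backslash G$ the probability measure $I^{-1}M(go)^3dg$, where the Haar measure projects to the volume of $X$. The random measure
\[
\mu^g=(g^{-1})_*\mu\,/\,M(go)
\]
lies in a fixed compact set of Radon measures on $\mathcal F$, for the vague topology.

Call a sequence $(X_i,S_i)$ \emph{convergent} if the laws of $\mu_i^g$ converge to the law of a random measure $\nu$. Every sequence has a convergent subsequence. The measures
\[
\Lambda_i=\EE\,(\mu_i^g)^{\otimes3}=I_i^{-1}\int_{\Gamma_i\backslash G}\big((g^{-1})_*\mu_i\big)^{\otimes3}dg
\]
on $\mathcal F^3$ are $G$-invariant. Hence so is their limit $\Lambda=\EE\,\nu^{\otimes3}$, and $\Lambda\ne0$ by \eqref{e1}. A convergent sequence will be called \emph{laminar} if:
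\begin{itemize}
\item[(L1)] almost surely $\nu=\int\mu_Z\,dm(Z)$ for a Radon measure $m$ on the space of planes;
\item[(L2)] for the $G$-invariant Radon measure $\lambda=\EE\,m^{\otimes3}$, almost every triple of planes satisfies $Z_1=Z_2=Z_3$ or $Z_1\cap Z_2\cap Z_3=\emptyset$.
\end{itemize}

\subsection{Basic reductions}

\begin{prop}\label{p1}
Let $(X_i,S_i)$ be a laminar sequence, with $X_i$ congruence quotients and $S_i$ irreducible. Then $S_i$ is totally geodesic for all large $i$.
\end{prop}

\begin{prop}\label{p2}
A convergent sequence of $\epsilon_i$-geodesic submanifolds with $\epsilon_i\to0$ is laminar.
\end{prop}

Theorem \ref{t1} follows by applying both propositions to a convergent sequence of connected counterexamples with $\epsilon_i\to0$. For Proposition \ref{p1} we need one estimate on $X$ and one on $S$.

Fix a smooth even function $\chi$ of integral 1 supported in $[-1,1]$, and put $h_0(u)=\int\chi(t)\cos(t\sqrt u)\,dt$. We use freely the finite propagation speed of the wave equation and the resulting kernel estimates \cite{CGT}.

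\begin{lem}\label{green}
On a congruence quotient, the Green operator $\mathbf G$ on $\W$-valued $2c$-forms has norm at most $C$ on $L^3$.
\end{lem}

\begin{proof}
Put $b=n-2c$. By Kuga's lemma \cite[II.2]{BW}, a subquotient of $I(\tau,s)$ contributes to these forms the eigenvalue
\[
(n+2)^2-Q(\tau)-s^2,\qquad Q(\tau)=\Big(\sum\tau_i\Big)^2+2\sum\tau_i(\tau_i+n-2i).
\]
By Frobenius reciprocity, $\tau$ is a weight of $\Lambda^{2c}\mathfrak p\otimes\mathfrak g$. Thus $\tau=\tau'+\tau''$, where $\tau'$ has $u$ entries $1$, $v$ entries $-1$ and all others zero, $u+v\le2c$, and $\tau''$ is $0$, $\pm e_i$ or $e_i-e_j$. We have
\[
Q(\tau')\le(u-v)^2+2u(n-u)+2v(n-v)=n^2-(n-u-v)^2\le n^2-b^2 .
\]
Adding $e_i-e_j$ increases $Q$ by at most $4n+4$, and adding $\pm e_i$ by at most $4c+2n+3$. Hence $(n+2)^2-Q(\tau)$ is an integer $\ge b^2$. By (b), the spectrum on $X$ lies in $\mathbb Z_{\ge0}\cup[b^2-\theta^2,\infty)$. The spectrum on $B$ lies in $\mathbb Z_{\ge0}\cup[b^2,\infty)$ by the Plancherel theorem, since $s$ is an integer for the discrete series.

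Put
\[
h(u)=h_0(u)\prod_{j=1}^{b^2}\Big(1-\frac uj\Big),\qquad
J_t=h(\Delta)\,\frac{\cos\big(t\sqrt{\Delta-b^2}\big)}{\cosh bt}\qquad(t\ge0).
\]
The multiplier of $J_{t+1}-J_t$ vanishes at $0,1,\dots,b^2$. Its norm on $L^2(X)$ is therefore at most $Ce^{(\theta-b)t}$. On $B$, its product with $\Delta^l$ has $L^2$ operator norm at most $C_le^{-bt}$, so its kernel has $L^2$ norm at most $Ce^{-bt}$ in each variable. This kernel is supported at distance $\le t+2$. By Cauchy--Schwarz its $L^1$ norm is at most $Ce^{(n-b)t}=Ce^{2ct}$, and this bounds the norm on $L^\infty(X)$. Interpolation gives
\[
\|J_{t+1}-J_t\|_{L^3\to L^3}\le Ce^{-\frac23(n-3c-\theta)t}.
\]
Since $n-3c\ge1>\theta$, the $J_t$ converge exponentially fast in this norm. Their limit is the harmonic projector $\mathbf H$, which is thus uniformly bounded on $L^3$. Finally
\[
\mathbf G=(1-\mathbf H)\,\frac{1-h(\Delta)}{\Delta}+\frac1b\int_0^\infty e^{-bt}\cosh(bt)\,(J_t-\mathbf H)\,dt ,
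\]
and $(1-h(\Delta))/\Delta$ is given by a fixed integrable kernel on $B$.
\end{proof}

For a $\W$-valued $2c$-form $\Psi$ and $(y,Z)\in\mathcal F$, write the restriction of $\Psi$ to $T_yZ$ as $\Psi^\parallel+\Psi^\perp$. Here $\Psi^\parallel$ is proportional to $\Pi_Z\,\omega^c$ and $\Psi^\perp$ is orthogonal to it.

\begin{lem}\label{hodge}
There is $C_0=C_0(n)$ such that, if $S$ is irreducible and not totally geodesic, every smooth closed $\W$-valued $2c$-form $\Psi$ on $X$ satisfies
\[
\int_Sq(\Psi)\,d\mu\le0,\qquad\text{where }q(\Psi)=|\Psi^\parallel|^2-C_0|\Psi^\perp|^2 .
\]
\end{lem}

\begin{proof}
Let $S'$ be a projective resolution of $S$. Let $V'\subset V$ be the span of an irreducible component of $\tilde S$, so that $\dim V'>k+1$. The traceless self-adjoint endomorphisms of $V'$ form a direct summand $\W'$ of the variation $\W$ over $S'$. Denote the projection on $\W'$ by a prime. Then $|\Pi'|^2=(k+1)(\dim V'-k-1)/\dim V'\ge\frac12$.

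For any K\"ahler form on $S'$, the Laplacian on $\W'$-valued forms preserves Hodge types and commutes with the Lefschetz operator \cite[\S2]{Zu}. In particular the Hodge components of a flat section are flat. A flat section of type $(0,0)$ is an endomorphism of $V'$ having all points of our component as eigenlines. It is scalar, hence zero. If a flat section of one of the other types were nonzero, then it or its adjoint would have each of these lines as its image, which is absurd. Thus $H^0(S',\W')=0$.

Assume first that $S$ is smooth, and let $\Psi_0'=f\omega^c$ be the component of $\Psi'$ in $\W'\otimes\omega^c$. For a 1-form $\alpha$ we have $|\alpha\wedge\omega^c|^2=\frac{k-c}k|\alpha|^2|\omega^c|^2$. With the Green operator $\mathbf G_S$ of $S$, the coexact part of $f\omega^c$ therefore has squared norm
\[
(d\mathbf G_Sf\wedge\omega^c,\ df\wedge\omega^c)=\tfrac{k-c}k\,\|f\omega^c\|^2 ,
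\]
because $f$ has no harmonic part. The closed form $\Psi'$ is orthogonal to this coexact part, so
\[
\|\Psi_0'\|^2=(\Psi',f\omega^c)\le\sqrt{c/k}\ \|\Psi'\|\,\|\Psi_0'\| .
\]
For singular $S$ the same inequality follows by using $\omega+t\omega_{S'}$ and letting $t\to0$; the pointwise norms of $\Psi$ stay bounded.

As $c/k\le\frac12$, we obtain $\|\Psi_0'\|\le\|\Psi'-\Psi_0'\|\le\|\Psi^\perp\|$. Hence $\|(\Psi^\parallel)'\|\le2\|\Psi^\perp\|$, and the lower bound on $|\Pi'|$ finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{p1}}

Fix a smooth compactly supported $\psi\ge0$ on $B$ of integral 1. For a $G$-invariant function $F$ of $(x,Z_1,Z_2,Z_3)$, where $x\in Z_1$, put
\[
\Av(F)=\iint\psi(x)\,F\,d\mu_{Z_1}(x)\,d\lambda .
\]
By invariance this does not depend on $\psi$. By (L2) we can write $\Av=\Av_0+\Av_1$, where $\Av_0$ comes from the triples of equal planes and $\Av_1$ from those with empty intersection. Let
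\[
H=\sinh^2d(x,Z_2)+\sinh^2d(x,Z_3).
\]

\begin{lem}\label{atoms}
For $0<\eta\le1$ we have $\Av_1(1_{H\le\eta^2})\le C\eta^{4c+1}$. Moreover $\Av_0(1)>0$.
\end{lem}

\begin{proof}
Take a triple with empty intersection. Then $H$ is a positive semidefinite Hermitian form on $V_{Z_1}$, positive on negative vectors. Let $H_0=\inf_{Z_1}H$. The form $H'=H+H_0\langle\,,\rangle$ is positive semidefinite and has infimum 0 on $Z_1$. So its kernel contains a vector $v\ne0$ with $\langle v,v\rangle\le0$. The line $\mathbb Cv$ is unique: the kernel contains no positive vector if $H_0>0$, and no negative vector if $H_0=0$.

Up to a constant, $\log|\langle x,v\rangle|$ is a Busemann function on $Z_1$ or the function $\log\cosh$ of the distance to a point. Its gradient is $U=x+v/\langle v,x\rangle\in x^\perp$. We have
\[
|U|\le1,\qquad\operatorname{div}U=2k,\qquad0\le U\!\cdot\!H=2H'\le2H .
\]
Let $F=\chi_0(H)(\eta^2+H)^{-2c-1/2}$, where the cutoff $\chi_0\geq 0$ equals 1 on $[0,1]$ and 0 on $[2,\infty)$. Since $2k\ge4c+2$,
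\[
\operatorname{div}(FU)\ge F-C\,1_{H\le2}.
\]
Integration by parts turns $\Av_1(\operatorname{div}(FU))$ into the pairing of $-d\psi$ with a $G$-invariant vector-valued measure on $B$. Such a measure is zero. Hence $\Av_1(F)\le C$, which is the first assertion.

Cover $B_1$ by $C\eta^{-2n}$ balls of radius $\eta/4$. Minkowski's inequality and the invariance of $\Lambda$ give
\[
0<\Lambda(B_1^3)\le C\eta^{-6n}\Lambda(B_{\eta/4}^3)\le C\eta^{-6n+2n+4k}\Av(1_{H\le\eta^2})=C\eta^{-4c}\Av(1_{H\le\eta^2}).
\]
If $\Av_0(1)$ were zero, the right side would be $O(\eta)$.
\end{proof}

Suppose now, after passing to a subsequence, that no $S_i$ is totally geodesic. Fix a small $\eta>0$ and let $K=h_0(\eta^2\Delta)$ act on scalar forms on $B$. Its kernel is smooth, bounded by $C\eta^{-2n}$, and supported at distance $\le\eta$. The operator $K$ commutes with $d$ and is chain homotopic to the identity through an operator of finite propagation.

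For a plane $Z$, the form $\Theta_Z=K^2[Z]$ is therefore a Thom form. It is supported within $2\eta$ of $Z$ and satisfies $|\Theta_Z|\le C\eta^{-2c}$. Its restriction to $Z$ is invariant and represents the Euler class on a compact quotient of $Z$, so
\begin{equation}\label{euler}
\Theta_Z|_Z=(-\omega/\pi)^c .
\end{equation}

Let $K$ act on $\W$-valued currents through the flat trivialization over $B$. This action descends to $X_i$ and commutes with $d$. Put $A_i=K(\Pi\,[S_i])$. The quantity $|d^*dA_i|(go)/M(go)$ is a bounded continuous function of $\mu_i^g$. It vanishes on measures as in (L1), because $\Pi_Z[Z]$ is closed. Hence $\|d^*dA_i\|_3^3=o(I_i)$. By Lemma \ref{green}, the form $R_i=\mathbf Gd^*dA_i$ satisfies $\|R_i\|_3^3=o(I_i)$, and therefore
\[
\int_{S_i}|KR_i|^2d\mu\le C_\eta\int_{X_i}M|R_i|^2=o(I_i),\qquad
\int_{S_i}|KA_i|^2d\mu\le C_\eta I_i .
\]
The form $K(A_i-R_i)$ is closed. Lemma \ref{hodge} gives
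\begin{equation}\label{neg}
\limsup_i\ I_i^{-1}\int_{S_i}q(KA_i)\,d\mu\le0 .
\end{equation}

The expression in \eqref{neg} is the integral against $\Lambda_i$ of a fixed continuous function of compact support. It converges to
\[
\Av\big(q(\Pi_{Z_2}\Theta_{Z_2},\ \Pi_{Z_3}\Theta_{Z_3})\big),
\]
where $q$ is polarized and evaluated at $(x,Z_1)$. On triples of equal planes the integrand is a positive constant $q_0$ independent of $\eta$, by \eqref{euler}. On the others it is $O(\eta^{-4c})$ and is supported in $H\le C\eta^2$. By Lemma \ref{atoms} the limit is $q_0\Av_0(1)+O(\eta)$, which is positive for small $\eta$. This contradicts \eqref{neg}.\qed

\subsection{Proof of Proposition \ref{p2}}

Call the connected components of $\tilde S_i$ \emph{sheets}. Their geodesics have curvature at most $\epsilon_i$ in $B$, so they are uniform quasi-geodesics. Hence, in a ball of fixed radius, each sheet is $C^1$-close to a single plane. This gives (L1). For (L2) we must exclude non-transverse intersections, which can occur locally as limits of disjoint sheets.

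Let $\mathcal S_i\subset B\times B\times B$ be the union of the products of three sheets which are not all equal. It is a closed submanifold of dimension $D=3k>2n$, disjoint from the diagonal. Along a subsequence, its contribution to $\Lambda_i$ converges to $\int\mu_{Z_1}\otimes\mu_{Z_2}\otimes\mu_{Z_3}\,d\lambda'$. The measure $\lambda'$ is $G$-invariant, and $\lambda-\lambda'$ is carried by triples of equal planes. We show that $Y=Z_1\cap Z_2\cap Z_3$ is empty $\lambda'$-almost everywhere.

Suppose not, and let $y_0$ be the least dimension of a nonempty $Y$ occurring with positive measure. Transverse intersections persist under perturbation, so no product in the support of $\lambda'$ meets the diagonal transversally. Hence $y_0\ge D-2n+1\ge2$.

\paragraph{Blowing up the diagonal.}
Let $\mathcal X$ be the blow-up of the diagonal of $B\times B\times B$. Its exceptional divisor $E$ is the bundle of lines in $TB\oplus TB$. Put
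\[
\rho^2=\sinh^2d(x_1,x_2)+\sinh^2d(x_1,x_3).
\]
In ball coordinates $\rho^2$ is a positive Hermitian form in $(x_2-x_1,x_3-x_1)$ with smooth coefficients. So $\Omega=\ddb\log\rho$ extends from $\mathcal X\setminus E$ to a smooth form on $\mathcal X$. Pull $\omega$ back from the first factor and set $\xi=\Omega-\omega$. The curvature of $B$ gives, on $E$ at a unit vector $(v_2,v_3)$,
\begin{equation}\label{xi}
\xi=\omega_{FS}+\phi,\qquad\phi(w,w)=|\langle w,v_2\rangle|^2+|\langle w,v_3\rangle|^2 ,
\end{equation}
where $\omega_{FS}$ is the vertical Fubini--Study form and $\phi$ is horizontal.

In particular $\Omega|_E>0$, so $\ddb(\log\rho+C\rho^2)$ extends to a K\"ahler form on a tube $\{\rho\le\rho_0\}$. This form is exact on $\Gamma_i\backslash\mathcal S_i$. By Stokes' theorem the volume of $\Gamma_i\backslash\mathcal S_i$ in $\{\rho\le\rho_0/2\}$ is bounded by a constant times its volume in $\{\rho_0/2\le\rho\le\rho_0\}$, hence by $CI_i$. Along a subsequence we thus have, on $\mathcal X$,
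\[
T_i:=I_i^{-1}\int_{\Gamma_i\backslash G}[g^{-1}\mathcal S_i]\,dg\ \longrightarrow\ \int[\hat{\mathbf Z}]\,d\lambda'+R .
\]
Here $\hat{\mathbf Z}$ is the strict transform of $\mathbf Z=Z_1\times Z_2\times Z_3$, and $R$ is a closed positive current on $E$. Put $j=D-y_0+2\le D$. We shall show that the nonnegative measure $\xi^j\wedge\omega^{D-j}\wedge R$ is both zero and nonzero.

\paragraph{Vanishing.}
Let
\[
\beta=\omega^{D-j}\wedge\sum_{l=0}^{j-1}\xi^l\wedge(-\omega)^{j-1-l}.
\]
Since $\omega^D=0$, we have $\Omega\wedge\beta=\xi^j\wedge\omega^{D-j}$. With $\chi_0$ as before, let $\Omega_t$ be the smooth extension to $\mathcal X$ of
\[
\ddb\Big(\chi_0(\rho)\log\frac{\rho}{\sqrt{\rho^2+t^2}}\Big),\qquad 0<t\le1 .
\]
It restricts to $\Omega$ on $E$, and $\int_{\Gamma_i\backslash\mathcal S_i}\Omega_t\wedge\beta=0$ by Stokes' theorem. Letting $i\to\infty$, we get
\begin{equation}\label{flux}
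\int\psi(x_1)\,\Omega\wedge\beta\wedge R=-\int\Big(\int_{\hat{\mathbf Z}}\psi(x_1)\,\Omega_t\wedge\beta\Big)d\lambda' .
\end{equation}
As $t\to0$, the currents $-\Omega_t\wedge[\hat{\mathbf Z}]$ tend to $\pi[\hat{\mathbf Z}\cap E]$ by the Poincar\'e--Lelong equation. Their masses on a compact set are bounded independently of $t$ and $\mathbf Z$. Indeed, $\pm\Omega_t$ is dominated there by a fixed K\"ahler form plus $C\,\ddb\log(|x_2-x_1|^2+|x_3-x_1|^2+t^2)$, and B\'ezout's theorem applies since $\mathbf Z$ is linear. So we may pass to the limit in \eqref{flux}.

The intersection $\hat{\mathbf Z}\cap E$ is the projective bundle over $Y$ of
\[
N=\{(u_2-u_1,\ u_3-u_1):u_l\in TZ_l\},\qquad\operatorname{rk}N=f=D-\dim Y .
\]
The bundle $N\otimes L$ is the orthogonal sum of a flat bundle and two copies of $TY\otimes L=V_Y/L$. Its total Segre form is therefore $(1+\omega/\pi)^2$. In other words, the fibre integral of $\xi^{f-1+l}$ is $\pi^{f-1}\binom2l\omega^l$. For almost every triple with $Y\ne\emptyset$ we have $j\ge f+2$. The fibre integral of $\beta$ is then a multiple of $1-2+1=0$. By \eqref{flux} and invariance,
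\begin{equation}\label{zero}
\xi^j\wedge\omega^{D-j}\wedge R=0 .
\end{equation}

\paragraph{Non-vanishing.}
Over $B_1^3$, write $T_i=\int[P]\,d\pi_i(P)$, where $P$ runs over products of three sheets. The total masses of the $\pi_i$ are bounded, and so are the integrals of the volume of $P$ in $\mathcal X$. Hence the $\pi_i$ are tight as measures on the space of closed positive currents. By Bishop's compactness theorem, a limit measure is carried by analytic cycles $[\hat{\mathbf Z}]+R_P$ which are limits of such products. Here $\mathbf Z$ is distributed according to $\lambda'$, and $R_P$ is an effective $D$-cycle in $E|_Y$. By Fatou's lemma the integral of the $R_P$ is at most $R$. By \eqref{zero}, we can choose such a cycle with $Y\cap B_1\ne\emptyset$, $\dim Y=y_0$ and $\xi^j\wedge\omega^{D-j}\wedge R_P=0$.

The approximating products miss $E$, and proper intersections are continuous. Hence the support of $R_P$ contains $\hat{\mathbf Z}\cap E$, and some component $R_0$ of $R_P$ dominates $Y\cap B_1$. Its general fibres are projective varieties of dimension $f=D-y_0$. On $R_0$, by \eqref{xi},
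\[
\xi^j\wedge\omega^{D-j}\ \ge\ \omega_{FS}^f\wedge\phi^2\wedge\omega^{y_0-2}.
\]
The form $\phi^2\wedge\omega^{y_0-2}$ is a positive multiple of the volume form of $Y$, unless the projections of $v_2,v_3$ on $TY$ are dependent. This happens on a subvariety of the fibre $\mathbb P^{2n-1}$ of dimension $2n-y_0<f$. So $\xi^j\wedge\omega^{D-j}$ has positive mass on $R_0$, a contradiction. This proves Proposition \ref{p2}, and with it Theorem \ref{t1}.\qed

\section{Gap rigidity for hypersurfaces by intersection numbers}

\subsection{Statement of main results}

In this section $k=n-1$ and $n\ge4$. For an irreducible hypersurface $S\subset X$, possibly singular, put
\[
\delta(S)=\frac{(S+L)\cdot S\cdot L^{n-2}}{S\cdot L^{n-1}},\qquad a(S)=\frac{\vol S}{\vol X}.
\]
For smooth $S$, the Gauss equation shows that $\delta(S)$ is a constant multiple of the mean value of $|\sigma|^2$. The inequality $\delta(S)\ge0$ is the relative proportionality inequality.

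\begin{theo}\label{t2}
For $n\ge4$ there is $\kappa=\kappa(n)>0$ with the following property. Let $S$ be an irreducible hypersurface of a congruence quotient of $B^n$. If $S$ is not totally geodesic, then
\[
{\rm(i)}\quad\delta(S)\ge\kappa,\qquad\qquad{\rm(ii)}\quad\vol S\ge\kappa\vol X .
\]
\end{theo}

Applying (ii) to each component in a covering, we obtain a strong approximation statement which is linear in the degree of $S$.

\begin{coro}
For $S$ as in Theorem \ref{t2} and not totally geodesic, the preimage of $S$ in any congruence covering of $X$ has at most $a(S)/\kappa$ irreducible components.
\end{coro}

\subsection{Basic reductions}

For a measure $\nu$ on $\mathcal F$, put
\[
\Phi_r(\nu)=\iint_{x,y\in B_r}\sinh^2d(x,Z)\ d\nu(x,Z')\,d\nu(y,Z).
\]
This is lower semicontinuous in $\nu$. Suppose that $\nu\ne0$ is a limit of multiples of volume measures of hypersurfaces and that $\Phi_r(\nu)=0$ for all $r$. For almost every $(y,Z)$, the closed positive current defined by $\nu$ is supported in $Z$, so it is a multiple of $[Z]$. Hence $\nu$ is a multiple of a single $\mu_Z$.

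\begin{prop}\label{p3}
For each $r$, the expectation $\EE\big[1_{M(go)\ge t\,a(S)}\,\Phi_r(\mu^g)\big]$ tends to $0$ as $t\to\infty$, uniformly over all hypersurfaces of all congruence quotients.
\end{prop}

\begin{prop}\label{p4}
Let $\Sigma_i\subset B$ be smooth closed complex hypersurfaces with volume measures $\mu_i$, and let $N_i>0$. Suppose that $\mu_i/N_i\to\nu$ on $\mathcal F$ and that $\int_{\Sigma_i\cap B_r}|\sigma|^2=o(N_i)$ for all $r$. Then $\nu=\int\mu_Z\,dm(Z)$, and the planes in the support of $m$ are pairwise disjoint.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t2}]
By Proposition \ref{p1}, it suffices to show that a convergent sequence with $a_i=a(S_i)\to0$ or with $\delta_i=\delta(S_i)\to0$ is laminar. We shall see on the way that $\delta\ge0$ for singular $S$ as well.

Let $a_i\to0$ and take $t_i=a_i^{-1/2}$. By Lelong's lower bound for volumes, $M(go)\ge C_r^{-1}$ whenever $B(go,r)$ meets $\tilde S_i$. So for large $i$ we have $\Phi_r(\mu_i^g)=0$ wherever $M(go)<t_ia_i$. Proposition \ref{p3} now shows that almost surely $\Phi_r(\nu)=0$ for all $r$. The sequence is laminar.

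For the other case, write $\tilde S=\{\varphi=0\}$ with $\varphi$ holomorphic and reduced. The function $\log|d\varphi|$ is quasi-plurisubharmonic, and its polar set meets $\tilde S$ in codimension at least 2 in $B$. So
\[
\gamma=(\ddb\log|d\varphi|+\omega)\wedge\omega^{n-2}\wedge[\tilde S]
\]
is a well-defined measure. It does not depend on $\varphi$. Comparing $|d\varphi|$ with the norm given by a smooth metric on $\mathcal O(S)$, we see that its total mass on $X$ is $C\delta(S)\vol S$. Apply the monotone continuity theorem \cite[III.4.5]{De} to $\log\max(|\varphi|,\eta)$. It shows that $\gamma$ is the limit, as $\eta\to0$, of the averages over $|w|=\eta$ of the corresponding measures on $\{\varphi=w\}$. On a smooth level set that measure is $C|\sigma|^2$ times the volume. In particular $\gamma\ge0$.

Let $\delta_i\to0$, and choose $t_i\to\infty$ with $t_i^2\delta_i\to0$. The mean of $M$ is $Ca_i$, so $I_i\ge C^{-1}a_i^3\vol X_i$. Therefore
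\[
\EE\Big[1_{M(go)<t_ia_i}\,\frac{\gamma_i(B(go,r))}{M(go)}\Big]\le C_r\,\frac{t_i^2a_i^2\,\delta_i\vol S_i}{I_i}\le C_r\,t_i^2\delta_i\to0 .
\]
Combine this with Proposition \ref{p3}. Every $\nu$ in the support of the limit law is then a subsequential limit of measures $\mu_i^{g_i}$ such that either $\Phi_r(\mu_i^{g_i})\to0$ for all $r$, or $\gamma_i(B(g_io,r))=o(M(g_io))$ for all $r$. In the first case $\nu$ is a multiple of some $\mu_Z$. In the second we replace $g_i^{-1}\tilde S_i$ by a suitable nearby smooth level set and apply Proposition \ref{p4}. So (L1) and (L2) hold.
\end{proof}

\subsection{Proof of Proposition \ref{p3}}

The point is that the first nonzero automorphic eigenvalue, $4(n-1)$, corresponds exactly to the volume growth of a plane. Put
\[
\mathcal A_Rf(x)=\sinh^{-2k}R\int_{B(x,R)}f ,
\]
and let $\mathcal A_R^0f$ be $\mathcal A_Rf$ minus its mean over $X$. For $f\ge0$, that mean is at most $Ce^{2R}$ times the mean of $f$.

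\begin{lem}\label{balls}
Let $2\le p<p_0=4-\theta$. The operators $\mathcal A_R^0$, $R=1,2,\dots$, form a bounded Cauchy sequence for the operator norm on $L^p(X)$, uniformly in the congruence quotient $X$.
\end{lem}

\begin{proof}
The spherical function of parameter $s=n-2$ is positive and asymptotic to $Ce^{-2r}$. So $\mathcal A_R$ acts on the corresponding eigenspace by a number $v_R>0$ which has a positive limit. By part (a) of the Bergeron--Clozel theorem, all other nonconstant eigenfunctions have $|\operatorname{Re}s|\le n-p_0$, and their spherical functions are bounded by $Ce^{-p_0r}$. Hence $\mathcal A_{R+1}^0/v_{R+1}-\mathcal A_R^0/v_R$ has norm at most $Ce^{(2-p_0)R}$ on $L^2$, and at most $Ce^{2R}$ on $L^\infty$. Its norm on $L^p$ is at most $Ce^{2(1-p_0/p)R}$, which is summable.
\end{proof}

For an integer $R\ge2r+3$ and $y\in\tilde S$, let
\[
w_R(x,y)=e^{-2kR}\ \frac{\sinh^2d(x,Z_y)}{\cosh^2d(x,y)}\ 1_{R\le d(x,y)\le R+1}.
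\]
We use two forms of the Lelong--Jensen formula \cite[III.5--6]{De}, one in each variable.

First take ball coordinates $z$ centred at $y$. The fraction in $w_R$ is then $|\ell(z)|^2$ for a linear form $\ell$, so it is plurisubharmonic. Its integral against $d^c|z|^2\wedge(dd^c|z|^2)^{k-1}$ over $\tilde S\cap\partial B(y,R')$ thus dominates its integral against $(dd^c|z|^2)^k$ over $\tilde S\cap B(y,R')$. The first of these forms has hyperbolic norm $O(e^{-2kR'})$. Integrating over $R\le R'\le R+1$, we get
\begin{equation}\label{j1}
\int_{B(y,2r)}\sinh^2d(x,Z_y)\,d\mu(x)\le C_r\int w_R(x,y)\,d\mu(x).
\end{equation}

Next, in coordinates centred at $x$, Lelong's monotonicity formula reads
\[
\frac{\mu(B(x,R_2))}{\sinh^{2k}R_2}-\frac{\mu(B(x,R_1))}{\sinh^{2k}R_1}=\int_{R_1\le d(x,y)\le R_2}\frac{\sinh^2d(x,Z_y)}{\sinh^{2n}d(x,y)}\,d\mu(y).
\]
If $d(x,x')\le1$, then $\sinh^2d(x,Z)\le C\int_{B(x',1)}\sinh^2d(\cdot,Z)$ for every $Z$, by equivalence of norms on $V^*$. Put $f(x)=\mu(B(x,1))$. Since radial convolutions commute,
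\begin{equation}\label{j2}
\int w_R(x,y)\,d\mu(y)\le C\,(\mathcal A_{R+3}-\mathcal A_{R-2})f(x')\qquad\text{whenever }d(x,x')\le1 .
\end{equation}

Write $a=a(S)$. By \eqref{j1}, after changing $t$ by a factor depending on $r$, the expectation in Proposition \ref{p3} is at most $C_r/I$ times
\[
\iint_{M(y)\ge ta}w_R(x,y)\,M(y)\,d\mu(x)\,d\mu(y),
\]
the integral being taken over $\Gamma\backslash(\tilde S\times\tilde S)$. Fix $0<\eta<1$ and split this integral in two.

Where $M(x)\ge\eta M(y)$, bound $M(y)$ by $M(x)/\eta$ and note that $a\le M(x)/(\eta t)$. By \eqref{j2}, \eqref{e1} and H\"older's inequality, this part is at most
\[
\frac{CI}\eta\Big(\frac{e^{2R}}{\eta t}+\|\mathcal A^0_{R+3}-\mathcal A^0_{R-2}\|_{L^3\to L^3}\Big).
\]

For the rest, fix $\alpha>0$ with $p=3/(1-\alpha)<p_0$, and bound $M(y)$ by $\eta^\alpha M(y)^{1+\alpha}M(x)^{-\alpha}$. Since $w_R\le e^{-2kR}$, for $d(y,y')\le1$ we have
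\[
\int w_R(x,y)M(x)^{-\alpha}d\mu(x)\le C\mathcal A_{R+3}(M^{1-\alpha})(y')\le Ce^{2R}a^{1-\alpha}+C|\mathcal A^0_{R+3}(M^{1-\alpha})(y')| .
\]
Apply H\"older's inequality with exponents $3/(2+\alpha)$ and $p$, and then Lemma \ref{balls}. This part is at most $CI\eta^\alpha(e^{2R}t^{\alpha-1}+1)$.

Now let $t\to\infty$, then $R\to\infty$ using Lemma \ref{balls}, and finally $\eta\to0$.\qed

\subsection{Proof of Proposition \ref{p4}}

The statement is in the spirit of the laminarity criteria for limits of curves, cf.\ de Th\'elin \cite{dT}. Planes are affine in ball coordinates, and the Euclidean and hyperbolic second fundamental forms have comparable norms on compact sets. We may therefore use the Euclidean metric.

The derivative of $y\mapsto Z_y$ is $O(|\sigma|)$. Let $f$ be a test function on the space of planes. By Cauchy--Schwarz, the boundary of $T_i^f=f(Z_y)[\Sigma_i]/N_i$ tends locally to zero in mass, so the limit of $T_i^f$ is closed. Disintegrate $\nu$ over the space of planes. Almost every conditional measure defines a closed current of top dimension on its plane $Z$, so it is a multiple of $\mu_Z$. Thus $\nu=\int\mu_Z\,dm(Z)$.

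Suppose that two distinct planes $Z,Z'$ in the support of $m$ meet at $x_0$. Let $U\Subset B$ be a Euclidean ball of centre $x_0$ and radius $4r$. We slice $\Sigma_i=\{\varphi_i=0\}$ by complex affine 2-planes $P+w$, obtaining curves $\mathcal C_i\subset U$ which are smooth for almost all $(P,w)$. If $\mathcal K\le0$ is the Gauss curvature of $\mathcal C_i$, then $|\mathcal K|\,dA$ is a constant multiple of $\ddb\log\|d\varphi_i|_P\|$. The average of $\log\|d\varphi_i|_P\|$ over $P$ is $\log\|d\varphi_i\|$ plus a constant. Hence
\[
\iint\Big(\int_{\mathcal C_i}|\mathcal K|\Big)dw\,dP\le C\int_{\Sigma_i\cap U}|\sigma|^2=o(N_i).
\]
Pass to a subsequence and fix $P$ such that $Z$ and $Z'$ cut $P+x_0$ in distinct lines, and $\int_{\mathcal C_i}|\mathcal K|=o(N_i)$ for almost all $w$.

Take $f\ge0$ concentrated near $Z$ with $f(Z)>0$, and a bump function $\chi_1\ge0$ concentrated near $x_0$. The functions $w\mapsto N_i^{-1}\int_{\mathcal C_i}\chi_1f(Z_y)\,dA$ have uniformly bounded variation, since $T_i^f$ and its boundary have locally bounded mass. They converge in $L^1$ to the corresponding function for $\nu$, which is positive for slices passing near $x_0$. The same holds for $Z'$. So we can fix a slice and a subsequence such that $\int_{\mathcal C_i}|\mathcal K|=o(N_i)$ and $\mathcal C_i$ contains two subsets, each of area bounded below by a positive multiple of $N_i$, with the following properties. Both lie as close to $x_0$ as we wish, and their tangent lines are as close as we wish to the directions of $Z$ and of $Z'$ respectively.

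Fix a small $\eta>0$. Call a point of $\mathcal C_i$ within Euclidean distance $r$ of $x_0$ \emph{bad} if its intrinsic disc of radius $r$ carries $\int|\mathcal K|\ge\eta$. A maximal set $F$ of bad points with disjoint discs has at most $\eta^{-1}\int|\mathcal K|$ elements, and every bad point is within intrinsic distance $2r$ of $F$. Along geodesics minimizing the distance to $F$, the polar area density $J$ satisfies $J''=|\mathcal K|J$, so $J(t)\le t+t\int_0^t|\mathcal K|J$. The bad points therefore have area at most
\[
4\pi r^2\,\#F+2r^2\int_{\mathcal C_i}|\mathcal K|=o(N_i).
\]
For large $i$, each of our two subsets thus contains a point which is not bad. On the discs of radius $r/2$ around these points the curvature is uniformly small if $\eta$ is small. This is the small-energy estimate of Choi--Schoen \cite{CS}, whose proof by rescaling applies to intrinsic discs of complex curves. The two discs are then $C^1$-close to flat discs crossing transversally at $x_0$, so they cross as well. This contradicts the smoothness of $\mathcal C_i$.\qed

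\subsection{Failure on non-congruence coverings}

The following example adapts the isogeny construction of \cite[\S1]{EM2}.

\begin{prop}
For every $n\ge2$ there are compact arithmetic quotients $X_m$ of $B^n$ and smooth connected hypersurfaces $S_m\subset X_m$, not totally geodesic, with $\vol S_m/\vol X_m\to0$.
\end{prop}

\begin{proof}
By Kazhdan \cite{Ka}, some congruence quotient $X$ has a nonconstant Albanese map $X\to A$. Pull back multiplication by $m$ on $A$. We get an \'etale covering $X_m\to X$ and a nonconstant map $f_m:X_m\to A$ with $\sup|df_m|=O(1/m)$. Let $S_m$ be a component of the preimage of a general member of a fixed very ample linear system on $A$. It is smooth, and $\vol S_m=O(m^{-2})\vol X_m$. Its normal bundle is globally generated, so it is not totally geodesic.
\end{proof}

\section{Overview on gap rigidity in rank one}

\subsection{Other groups and dimensions}

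Theorem \ref{t1} does not settle the question of Eyssidieux--Mok for arbitrary discrete groups. Its proof uses the congruence hypothesis only in Lemma \ref{green}. A general arithmetic lattice cannot simply be replaced by a congruence lattice containing it, because the image of $S$ may then cross itself. The condition $n>3c$ enters in Lemma \ref{green}, in Lemma \ref{atoms} and in Proposition \ref{p2}, each time because the argument is cubic in the current $[S]$. The theorem of Cao--Mok suggests a wider range.

\begin{ques}
Does Theorem \ref{t1} hold whenever $2k>n$, and in particular for $(B^3,B^2)$?
\end{ques}

\subsection{Exceptional divisors}

Our constants are obtained by compactness and are not explicit. Theorem \ref{t2}(i) says that an irreducible hypersurface with $S^2\cdot L^{n-2}<-(1-\kappa)\,S\cdot L^{n-1}$ is totally geodesic. It is natural to ask whether one may take $\kappa=1$ there.

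\begin{ques}
On a congruence quotient of sufficiently large dimension, is every irreducible hypersurface with $S^2\cdot L^{n-2}<0$ totally geodesic?
\end{ques}

\end{document}
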